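\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{example}{Example}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\OO}{\mathcal O}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\At}{At}

\title{Hyperk\"ahler Manifolds and Birational Transformations in Dimension 6}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify the small contractions of projective hyperk\"ahler manifolds of dimension 6, with no assumption on the exceptional locus. Exactly four singularities occur, all hypertoric. Consequently every birational map between such manifolds is composed of flops, each of which is a Mukai elementary transformation away from finitely many points of its base, and a composite of three or seven such transformations near each of these points.
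\end{abstract}

\maketitle

\section{Introduction and statement of main theorem}

This paper extends the classification of birational transformations of hyperk\"ahler fourfolds to dimension 6. As in \cite{BHL}, a hyperk\"ahler manifold means a projective manifold with a holomorphic symplectic form.

\begin{theorem}\label{main}
Every birational map between hyperk\"ahler sixfolds is, up to isomorphism, a composite of flops $X_i\to Y_i\leftarrow X_{i+1}$ of hyperk\"ahler manifolds. For each $i$ there is a finite set $\Sigma_i\subset Y_i$ with the following properties.
\begin{enumerate}
\item Over $Y_i\setminus\Sigma_i$ the flop is a Mukai elementary transformation. Its centre is a disjoint union of copies of $\PP^3$ and of $\PP^2$-bundles over smooth surfaces.
\item Over an analytic neighbourhood of a point of $\Sigma_i$ it is a flop $X_\theta\dashrightarrow X_{-\theta}$ of type {\rm(H3)} or {\rm(H4)} below. There it is a composite of three, respectively seven, Mukai elementary transformations.
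\end{enumerate}
\end{theorem}

A Mukai elementary transformation (MET) blows up a $\PP^k$-bundle of codimension $k$ and contracts the other ruling of the exceptional divisor \cite{Mu}. To describe the local models, let $(\C^*)^s$ act on $\C^{s+3}$ through one of the following lists of characters:
\begin{enumerate}
\item[(H1)] $s=1$: \ $1,1,1,0$;
\item[(H2)] $s=1$: \ $1,1,1,1$;
\item[(H3)] $s=2$: \ $(1,0),(1,0),(0,1),(0,1),(1,1)$;
\item[(H4)] $s=3$: \ the six positive roots of $\mathfrak{sl}_4$, in the root lattice.
\end{enumerate}
The Hamiltonian reduction of $T^*\C^{s+3}$ at $0$ is an affine hypertoric sixfold \cite{HS,Ng}. Its projective crepant resolutions are the GIT quotients $X_\theta$, where $\theta$ avoids the hyperplanes spanned by the characters \cite{BCS}. In the first two cases $X_\theta$ is $T^*\PP^2\times\C^2$ and $T^*\PP^3$. In the last two there are three and seven hyperplanes. Crossing one of them is a MET \cite{Kn}, and one passes from $\theta$ to $-\theta$ by crossing each once.

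Theorem \ref{main} rests on the following classification.

\begin{theorem}\label{contr}
Let $\pi:X\to Y$ be a small contraction of a hyperk\"ahler sixfold onto a normal projective variety. Over an analytic neighbourhood of any singular point of $Y$, the map $\pi$ is isomorphic to one of the resolutions {\rm(H1)--(H4)} near its central fibre.
\end{theorem}

In dimension 4, Burns, Hu and Luo \cite{BHL} factored birational maps into METs when the components of the indeterminacy are normal. Wierzba and Wi\'sniewski \cite{WW} removed that assumption; see also \cite{CMSB}. In higher dimension, Amerik, Soldatenkov and Verbitsky \cite{ASV} proved a form of the conjecture of Hu and Yau \cite{HY}, which gives METs after subsets of codimension greater than 2 are discarded. Li and Li \cite{LL} classified the isolated singularities with a projective symplectic resolution. In dimension 6 these results account for (H1) and (H2). They leave open what happens where a family of planes degenerates, and this is the case settled here. In \S4 we obtain the same classification in every dimension outside codimension 4.

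We start from the theorem of Namikawa and Odaka \cite{NO} that $Y$ is locally a cone. Like Brion and Fu \cite{BF} and Li and Li, we study the source of the $\C^*$-action on the resolution. We do not try to identify the components of the central fibre. Instead we remove the divisors that miss the source, classify the cones that remain, and determine how the divisors can be put back. This produces an action of a three-dimensional torus.

All four singularities occur.

\begin{example}
Let $S\subset\PP^3$ be a smooth quartic with hyperplane class $H$. Let $Y$ be the moduli space of $H$-semistable sheaves with Mukai vector $(0,H,4)$. A nearby general polarization gives a resolution by a hyperk\"ahler sixfold. It is small, because complementary subcurves of a plane section have intersection number at least 3. Take a nodal plane section with smooth components $C_i$, and line bundles $L_i$ on $C_i$ with $\chi(L_i)=\deg C_i$. By \cite{AS}, the germ of $Y$ at $\bigoplus L_i$ is the quiver variety of the Ext-quiver of the $L_i$. A line and a cubic give (H1), two conics give (H2), two lines and a conic give (H3), and four lines give (H4).
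\end{example}

The last two contractions in the example are not extremal. We do not know whether (H3) or (H4) can occur for an extremal contraction of a compact manifold. So we do not prove that the sets $\Sigma_i$ can be taken empty, and near them the factorization into METs is only local.

\section{Some general lemmas}

A function or form $f$ has weight $w$ for a $\C^*$-action if $t^*f=t^wf$. Projective bundles parametrize lines.

We first need a cone structure with integral weights. Integrality is proved in \cite{NO} under extra hypotheses, and for isolated singularities also in \cite{LL}.

\begin{proposition}\label{wt}
Let $Y$ be a projective symplectic variety with a projective symplectic resolution. Every analytic germ $(Y,y)$ is the germ at the vertex of an affine symplectic variety $C$ with a $\C^*$-action, for which the symplectic form has weight $2$ and nonconstant homogeneous functions have positive weight.
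\end{proposition}

\begin{proof}
Let $C$ be the metric tangent cone at $y$ of the singular Ricci-flat metric of a polarization. By \cite[Theorem 1.1]{NO}, $C$ is an affine symplectic variety with the same germ as $(Y,y)$. Its smooth locus is a hyperk\"ahler cone, whose dilations lie in an algebraic torus acting on $C$. Under dilation, nonconstant homogeneous functions have positive real weights and the symplectic form has weight 2. If $r$ is the radius, we must show that the flow of $I(r\partial_r)$ has period $2\pi$.

The space $C$ is a noncollapsed limit of Ricci-flat manifolds, and its metric singular set $S$ is its algebraic singular set \cite{DS}. By \cite{CN}, the $\epsilon$-neighbourhood of $S$ in a bounded region has volume $O(\epsilon^{c})$ for every $c<4$.

For an imaginary quaternion $v$, the field $v(r\partial_r)$ is Killing, has length $|v|r$, and preserves $\Omega=\{1<r<2\}\setminus S$. Write $e^vx$ for its time-one flow, where defined. The differential of $v\mapsto e^vx$ is that of the exponential map of $Sp(1)$, followed by the infinitesimal action. So for $x\in\Omega$ this map is $2$-Lipschitz on any ball on which it is defined.

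Call $x$ bad if $e^vx$ is undefined for some $|v|\le4$. Let $v_0$ be a shortest such vector and put $R(x)=|v_0|$. Then $e^{tv_0}x$ approaches $S$ as $t\to1$. If $\epsilon<R(x)$, the vectors with $|v|<R(x)$ and $|v-v_0|<\epsilon$ fill a volume at least a constant times $\epsilon^3$, and they move $x$ to within $2\epsilon$ of $S$. Each $e^v$ is injective and preserves volume. By Fubini's theorem, the bad points with $R(x)>\epsilon$ have volume $O(\epsilon^{c-3})$. Taking $c>3$, we see that the bad points have measure zero.

If $x$ is not bad, $e^vx$ is constant on the sphere $|v|=\pi$, as the exponential map is. Hence $e^{\pi I}x=e^{-\pi I}x$. The flow of $I(r\partial_r)$ lies in the torus and is complete, so $e^{2\pi I}$ is the identity.
\end{proof}

\begin{definition}
A \emph{cone} is a normal affine sixfold $Y$ with a $\C^*$-action and a symplectic form $\omega$ of weight 2 on its smooth locus, such that nonconstant homogeneous functions have positive weight and $Y$ has a small projective resolution. A \emph{model} of a normal variety $Y$ is a normal $\Q$-factorial variety with a small projective birational morphism to $Y$.
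\end{definition}

We identify divisors on $Y$ and on its models, and write $\rho(Y)$ for the rank of $\Cl(Y)$. A cone has terminal singularities. If one model of a terminal conical symplectic variety is smooth, then all are \cite[Corollary 31]{Na2}. So every model $X$ of a cone is a symplectic manifold. Connected groups acting on $Y$ act on $X$, and $H^i(X,\OO)=0$ for $i>0$. The odd cohomology of $X$ vanishes \cite{Ka}.

By \cite{BCHM}, any divisor can be made nef, hence semiample, by a sequence of flops, and the ample cones of the models are dense in $\Cl(Y)_{\mathbb R}$. Since $Y$ is affine, we also have:
\begin{equation}\tag{$\dagger$}
\parbox{0.82\textwidth}{A normal variety isomorphic to $Y$ in codimension one contains no divisor covered by complete curves.}
\end{equation}

For a component $F$ of $X^{\C^*}$, let $F^+$ and $F^-$ be the sets of points tending to $F$ as $t\to0$ and as $t\to\infty$. They are smooth affine bundles over the projective manifold $F$, and the $F^+$ stratify $X$ \cite{BB}. The cohomology of $F$ is an evenly shifted summand of that of $X$, so $b_1(F)=0$. The form $\omega$ pairs the tangent weights $w$ and $2-w$, so $F^-$ is isotropic. Let $\alpha$ be the contraction of $\omega$ with the Euler field. It vanishes on invariant isotropic subvarieties.

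The \emph{source} is the component $M$ for which $U=M^+$ is open. Its tangent weights lie in $\{0,1,2\}$. Let $\tau:U\to M$ be the limit map, and let $\mathcal A_w$ be the weight $w$ part of $\tau_*\OO_U$. The Poisson bracket makes $E=\mathcal A_1$ a symplectic bundle. It lets $\mathcal A_2$ act on $\OO_M$ and $E$, and so identifies $\mathcal A_2$ with the Atiyah algebra
\[
0\to\Sym^2E=\mathfrak{sp}(E)\to\At(E)\to T_M\to0 .
\]
Thus $U=U(M,E)$ depends only on $(M,E)$; compare \cite{Ro}. A point of $U$ over $b\in M$ is a vector $v\in E_b^*$ together with a linear form on $\At(E)_b$ extending $v^2$. The fixed locus of $-1\in\C^*$ is $\{v=0\}=T^*M$.

A \emph{boundary divisor} is a prime divisor in $X\setminus U$. Since $\Pic U=\Pic M$ and $U$ has only constant units, there are $\rho(Y)-\rho(M)$ of them.

\begin{lemma}\label{del}
Let $D$ be an effective divisor on a cone $Y$. Then $Y^D=\Spec\OO(Y\setminus D)$ is a variety with a small projective resolution. Every model of $Y^D$ is $X\setminus D$ for some model $X$ of $Y$.
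\end{lemma}

\begin{proof}
Choose $X$ on which $D$ is semiample, and let $X\to\bar X$ be the associated contraction. Then $Y^D$ is the complement of the ample image of $D$ in $\bar X$, and $X\setminus D$ resolves it. Given another model of $Y^D$, take an ample divisor on it and make its closure nef over $\bar X$ by flops over $\bar X$. Now $X\setminus D$ has a small morphism to the given model. This is an isomorphism by $\Q$-factoriality.
\end{proof}

If $D$ is invariant and $Y^D$ is a cone, we call $Y^D$ a \emph{deletion} of $Y$. This holds when $D$ is a sum of boundary divisors, since then $\OO(Y^D)\subset\OO(U)$. A deletion of a deletion is a deletion. For a deletion, the models $X\setminus D$ and $X$ have the same $M$ and the same $U$.

\begin{lemma}\label{src}
If $L$ is ample on $X$, then for $j\gg0$ the sections of $jL$ of lowest weight define the map $\tau:X\dashrightarrow M$.

Suppose that $U(M',E')$, with $M'$ smooth and projective, is equivariantly isomorphic to $Y$ in codimension one. If $M'\to M''$ is a birational morphism onto a normal $\Q$-factorial projective variety, then $M''$ is the source of a model of $Y$.
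\end{lemma}

\begin{proof}
The lowest weight part of $H^0(U,jL)$ is $H^0(M,jL)$, and these sections extend to $X$ for $j\gg0$. For the second statement, $\Cl(Y)=\Pic M'$. The sums of an ample class from $M''$ and a positive combination of the exceptional divisors fill an open cone. One of them is therefore ample on a model. The lowest weight sections of its multiples define the map $U(M',E')\to M''$.
\end{proof}

Next we describe a boundary divisor by a subvariety of $U$.

\begin{lemma}\label{adj}
Let $D$ be a boundary divisor. After flops away from $U$, there is a fixed component $F$ such that $F^+$ is dense in $D$ and $K=F^-\setminus F$ lies in $U$.
\end{lemma}

\begin{proof}
Run the minimal model program for $-D$. A flopping locus which misses $M$ misses $U$, being closed and invariant. The central fibre is connected, meets $D$ and contains $M$, so $-D$ is not nef while $U$ is intact. We therefore reach an extremal ray $R$ with $D\cdot R>0$ whose locus meets $M$.

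Linearize a nef divisor supporting $R$ and an ample divisor, and let $\mu_0(F)$ and $\mu(F)$ be their weights at a fixed component. Choose signs so that the increase along an orbit, from $t=0$ to $t=\infty$, is a positive multiple of the degree of its closure. Every $F\ne M$ is the upper end of a nonconstant orbit, so both functions are minimal at $M$.

No curve of $R$ lies in $M$, so some orbit closure starting in $M$ belongs to $R$. Hence there is $F\neq M$ with $\mu_0(F)=\mu_0(M)$. Choose it with $\mu(F)$ least. Then every orbit in $F^-\setminus F$ starts in $M$. Its closure belongs to $R$, and so meets $D$, necessarily in $F$.

Linearize the action near a point of $F$. A point off $F^+$ and sufficiently near this point can be moved by $\C^*$ close to a fixed compact subset of $F^-\setminus F$, so it lies in $U$. Therefore $D$ coincides with $F^+$ near $F$.
\end{proof}

In this situation we call $D$ \emph{adjacent}. The last argument also shows that $U\cup F^+$ is open and that $\tau$ extends to it. There is one negative weight $-a$ at $F$. The points of $K$ have stabilizer of order $a$, so $a\in\{1,2\}$. The variety $K$ is smooth and isotropic, and $F=K/\C^*$. Put $N=\OO(D)|_F$. If $a=1$, the weight one coordinates define a morphism $F\to\PP(E^*)$ which pulls $\OO(1)$ back to $N$. It is finite, since its fibres are complete and affine.

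\begin{lemma}\label{pole}
Let $D$ be adjacent, let $M^\circ\subset M$ be an open set meeting $\tau(K)$, and let $f$ be a function of weight $w$ on $U^\circ=\tau^{-1}(M^\circ)$.
\begin{enumerate}
\item $\ord_Df\ge-w/a$. For $w>0$, equality holds if and only if $f|_K\ne0$.
\item If $w=2$ and the Hamiltonian field of $f$ is tangent to $K$, then $\ord_Df\ge0$.
\item Let $x_1,\dots,x_k,\xi_1,\dots,\xi_k,y_1,\dots,y_{6-2k}$ be homogeneous Darboux coordinates embedding $U^\circ$ in $\C^6$, with $x_i$ of weight $a$ and conjugate to $\xi_i$. Suppose $K\cap U^\circ$ is open in the locus where all $\xi_i$, and all $y_i$ of positive weight, vanish. Then $\ord_D$ is the order along $u=0$ in the coordinates
\[
u=1/x_1,\qquad r=x_1\textstyle\sum x_i\xi_i,\qquad x_j/x_1,\quad x_1\xi_j\ \ (j\ge2),\qquad y_i .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Near a general $q\in F$ take an equation $u$ of $D$ of weight $-a$. If $f$ has a pole of order $j$, then $u^jf$ is a nonzero function of weight $w-aj$ on $F^+$, so $w\ge aj$. If $w=aj$, it is nonzero on $F$. On the other hand, regular functions of positive weight vanish on $F^-$.

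(2) The form $df$ vanishes on $TK^\perp\supset TK$, so $f|_K=0$ by homogeneity. This settles $a=2$. If $a=1$, then $uf$ is regular and restricts on $F^+$ to a linear form in the weight one coordinates. Its differential vanishes on $TK^\perp$, hence on $(T_qF^-)^\perp$, which contains the weight one directions. So this linear form is zero.

(3) By (1) and (2), $u$ is an equation of $D$ at its generic point, and $h=\sum x_i\xi_i$ and all the listed functions except perhaps $r=h/u$ are regular there. Up to sign the list is a Darboux system. So $du\wedge dr=du\wedge dh/u$ is regular. Hence $h$ is constant on $D$, and zero by homogeneity. Thus $r$ is regular. As $\omega^3$ does not vanish, the birational map to $\C^6$ given by the list is a local isomorphism at the generic point of $D$.
\end{proof}

Suppose a torus acts on $U$, preserves $\omega$, commutes with $\C^*$, and preserves $K$ for every boundary divisor. Its Hamiltonians, obtained from $\alpha$, have weight 2 and lie in $\OO(Y)$ by (2). So $\OO(Y)\subset\OO(U)$ is stable, and \emph{the torus acts on $Y$}.

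The next lemma uses the weight argument of Teleman \cite{Te}.

\begin{lemma}\label{one}
Suppose every boundary divisor $D_j$ of $X$ is adjacent with $a=1$. Then $H^i(M,E)\to\bigoplus_jH^i(F_j,N_j)$ is surjective for $i=0$ and bijective for $i>0$.
\end{lemma}

\begin{proof}
The local cohomology sheaf of $\OO$ along a stratum with normal bundle $\mathcal N$ is filtered by the sheaves $\det\mathcal N\otimes\Sym^l\mathcal N$. So its cohomology has weights at least the codimension of the stratum. In weight one, the open set $U\cup\bigcup F_j^+$ therefore has the same cohomology as $X$, which vanishes in positive degrees. Again in weight one, $H^i(U,\OO)$ is $H^i(M,E)$ and $H^{i+1}_{F_j^+}(\OO)$ is $H^i(F_j,N_j)$. Apply the long exact sequence.
\end{proof}

\begin{lemma}\label{curve}
Let $D$ be adjacent, $B=\tau(K)$ and $m=\dim M$.
\begin{enumerate}
\item If $a=2$, then $K$ is dense in the conormal variety of $B$ in $T^*M$, and $\dim B\le m-2$.
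\item If $a=1$ and $B=M$, then $\dim F>m$. If moreover $\dim F=m+1$, each component of a general fibre $F_b$ maps onto a line in $\PP(E_b^*)$.
\item If $m=0$, then $K=A\setminus0$ for an isotropic subspace $A\subset U=\C^6$ of dimension $2$ or $3$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $q\in F$ be general, and let $C\simeq\PP^1$ be the orbit closure joining $p\in M$ to $q$. The bundle $N_0=T_C^\perp/T_C$ is a sum of equivariant line bundles $L(w,w')$, with weight $w$ at $p$ and $w'$ at $q$. Here $w,w'\in\{0,1,2\}$, the degree is $(w-w')/a$, and $\omega$ pairs $L(w,w')$ with $L(2-w,2-w')$.

Moving $q$ identifies $T_qF$ with the invariant sections of $N_0$. Each summand $L(w,0)$ contributes one, vanishing to order $w/a$ at $p$. So exactly $\dim B$ summands are $L(0,0)$. If $a=1$, none is $L(2,0)$, because $F\to\PP(E^*)$ is an immersion at $q$. Counting summands gives
\[
T_X|_C=\OO(2)\oplus\OO(1)^{k-1}\oplus\OO^{6-2k}\oplus\OO(-1)^{k-1}\oplus\OO(-2),
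\]
where $k=m-\dim B$ if $a=2$, and $k=1+(\dim F-\dim B)+(m-\dim B)$ if $a=1$.

This bundle has $h^0=7$. Every component of $\operatorname{Hom}(\PP^1,X)$ consisting of nonconstant maps has dimension at least $7$ \cite[Proposition 2.2]{WW}. So this scheme is smooth at $C$, and the evaluation map has rank $6-k$ along $C$. By $(\dagger)$, $k\ge2$. This gives the inequalities in (1) and (2). For $a=2$, the weights at $F$ show that the conic variety $K$ is Lagrangian in $T^*M$, which completes (1).

If $k=2$, the evaluation map has constant rank $4$ near $C$, so its image is locally a smooth germ $W$ at $p$. For a nearby curve $C'$ through $p$, the space $T_pW$ is the fibre of the nonnegative part of $T_X|_{C'}$. Hence $T_pC'$ lies in the fixed plane $(T_pW)^\perp$. Applied to the orbit closures through $p$, this proves (2), and also (3) when $\dim F=1$.

There remains $m=0$, $\dim F=2$, so that $k=3$ and $K$ is Lagrangian. The deformations of $C$ meet $D$ once. By Lemma \ref{pole}(1) they are affine lines in $\C^6$ with direction in $K$. They form a smooth fourfold, which maps submersively to $F$ because the orbits give a section. The fibre over $q=[e]$ is a smooth surface germ in $\C^6/\C e$, invariant under homotheties. So it equals its tangent space, which is the fibre $T_eK/\C e$ of $\OO(1)^2$.

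Thus the spaces $T_eK=(T_eK)^\perp$ lie in the exceptional locus, of dimension at most $4$. Their union is dense in the cone over the dual variety of $F\subset\PP^5$. A smooth surface whose dual is not a hypersurface is a plane \cite{Ein}.
\end{proof}

We now identify the cones with a large torus. Give $\C^{2n}$ Darboux coordinates $x_i,\xi_i$. For $h\in\{0,\pm1\}^n$ with at least two nonzero entries, let $A(h)$ be spanned by the $x_i$-axes with $h_i=1$ and the $\xi_i$-axes with $h_i=-1$. Let $\nu_h$ be the valuation attached to $A(h)$ by the formulas of Lemma \ref{pole}(3).

\begin{lemma}\label{hyp}
Let $h_1,\dots,h_s$ be distinct such vectors, and let $R$ be the ring of polynomials on which all $\nu_{h_j}$ are nonnegative. Then $\Spec R$ is the affine hypertoric variety of the configuration $e_1,\dots,e_n,h_1,\dots,h_s$ in $\Z^n$. If it has a small projective resolution, then no two $h_j$ are proportional, and all minors of the matrix $(h_j)$ are $0$ or $\pm1$.
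\end{lemma}

\begin{proof}
Put $t_i=x_i\xi_i$ and $x^{[\lambda]}=\prod x_i^{\max(\lambda_i,0)}\xi_i^{\max(-\lambda_i,0)}$. The valuation $\nu_h$ is torus invariant, takes the value $-h\cdot\lambda$ on $x^{[\lambda]}$, and on $\C[t]$ is the order along $h\cdot t=0$. So
\[
R=\bigoplus_{\lambda\in\Z^n}x^{[\lambda]}\prod_j(h_j\cdot t)^{\max(h_j\cdot\lambda,0)}\,\C[t],
\]
which is the hypertoric ring. If there is a small resolution, $\Spec R$ is terminal. If $h_1=-h_2$, the divisor $h_1\cdot t=0$ of $\C^{2n}$ is exceptional over $\Spec R$ with discrepancy zero, which is impossible. A generic GIT quotient is a crepant orbifold, so it is a model, and hence smooth. This forces unimodularity \cite{HS}.
\end{proof}

For $n=3$ these conditions have the following consequences. The $h_j$ have distinct supports. On the intersection of two supports, which is nonempty, $h_i=\epsilon_{ij}h_j$ for a sign $\epsilon_{ij}$. If $\epsilon_{ij}=1$, the subspaces $A(h_i)$ and $A(h_j)$ meet and span a Lagrangian subspace. If $\epsilon_{ij}=-1$, their intersection is zero. For three of the vectors,
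\begin{equation}\label{sign}
\epsilon_{12}\epsilon_{23}\epsilon_{13}=
\begin{cases}-1&\text{if all three supports have size }2,\\ +1&\text{if one support has size }3.\end{cases}
\end{equation}
In the first case the other sign gives determinant $\pm2$. The second case is immediate.

Let $G$ be the linear algebraic group of symplectic automorphisms of a cone $Y$ commuting with $\C^*$. We say that $Y$ has \emph{full rank} if $G$ contains a three-dimensional torus. A \emph{shift} multiplies the $\C^*$-action by a cocharacter $\sigma$ of $G$. If the shifted action is again a cone, it has full rank if and only if $Y$ does, since $\sigma$ lies in a maximal torus of either group. If a shifted action has a fixed point on a model with all weights 1, then its attracting set is an open $\C^6$. The shifted action is then a cone with this point as source.

The following is a special case, with gradings, of a theorem of Namikawa \cite{Na3}.

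\begin{lemma}\label{full}
A cone of full rank is $\C^6$ or one of {\rm(H1)--(H4)}, with $s=\rho(Y)$. The grading comes from weights $c_i$ and $2-c_i$ on the coordinates $z_i,w_i$ of $T^*\C^{s+3}$.
\end{lemma}

\begin{proof}
The torus fixes a point of $M$, and acts on its tangent space as a maximal torus of $Sp_6$. After a shift all weights there are 1. The subspaces of Lemma \ref{curve}(3) are torus invariant, so they are of the form $A(h_j)$. By Lemma \ref{pole}(3), $\OO(Y)$ is the ring $R$ of Lemma \ref{hyp}.

The four possible supports cannot all occur. Indeed, the product of \eqref{sign} over the four triples would be $-1$, while each $\epsilon_{ij}$ appears twice. So $s\le3$. The characters of $(\C^*)^s$ are, up to sign, the unit vectors and the columns of the matrix with rows $h_j$. Up to signs and a change of basis they are (H1) or (H2) for $s=1$, (H3) for $s=2$, and (H4) for $s=3$.
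\end{proof}

\section{Proof of the main theorem}

We first prove the local statement.

\begin{theorem}\label{cones}
Every cone is $\C^6$ or one of {\rm(H1)--(H4)}.
\end{theorem}

By Lemma \ref{full} it suffices to show that a cone $Y$ has full rank. This takes Steps 1--5. Steps 6 and 7 deduce Theorems \ref{contr} and \ref{main}.

\medskip
\noindent\textbf{1. Minimal cones.} Choose a deletion $Y_0$ of $Y$ with $\rho(Y_0)$ least. No model of $Y_0$ has a boundary divisor.

\begin{lemma}\label{min}
Any model $X_0$ of $Y_0$ is one of the following.
\begin{enumerate}
\item[I.] $\C^6$, with weight $1$.
\item[II.] $T^*\PP^3$, with weight $2$ on the fibres.
\item[III.] $T^*\PP^2\times Q$, with weight $2$ on the fibres and weight $1$ on $Q=\C^2$.
\item[IV.] $T^*\PP(V_0\oplus V_1)$ with $\dim V_i=2$, where the homogeneous coordinates $z_0\in V_0$, $z_1\in V_1$, $w_0\in V_0^*$, $w_1\in V_1^*$ have weights $0,1,2,1$.
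\end{enumerate}
\end{lemma}

\begin{proof}
The complement of $U$ has codimension at least 2. By Lemma \ref{one}, $H^1(M,E)=0$. By Lemma \ref{src}, $M$ has no divisorial contraction to a $\Q$-factorial variety. Since $Y_0$ is klt, $\Proj\OO(Y_0)$ is of Fano type, hence rationally connected \cite{Zh}. It dominates $M$ rationally, so $M$ is rationally connected. If $M$ is a point we have type I.

\emph{Split bundles on $\PP^1$ and $\PP^2$.} Let $M=\PP^m$ with $m=1,2$, and let $E=\bigoplus(\OO(c_i)\oplus\OO(-c_i))$ with $c_i\ge0$. For $m=1$ the splitting is automatic. By $(\dagger)$ some $c_i$ is positive. The set $U$ is open in the Hamiltonian GIT quotient of $T^*\C^4$ by $\C^*$ with characters $(1^{m+1},c_i)$, and its complement has codimension 2. The first $m+1$ coordinates have weight 0 and the others weight 1. This quotient is a model, hence smooth, so all $c_i\le1$.

If exactly one $c_i$ equals 1, the source of the opposite quotient is a point. That model would have a boundary divisor. This leaves $m=1$ and $c_1=c_2=1$, which is type IV.

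\emph{The case $M=\PP^2$.} Suppose $E$ is nontrivial on a general line. By the Grauert--M\"ulich theorem there is a sequence $0\to\OO(c)\to E\to I_Z(-c)\to0$ with $c\ge1$ and $Z$ finite. Then $H^1(I_Z(-c))=0$, so $Z$ is empty and $E$ splits. This was just excluded.

So $E$ is trivial on a general line $\ell$. The Atiyah sequence restricted to such a line has a unique splitting $H_\ell$, since $T_M|_\ell=\OO(2)\oplus\OO(1)$. Each $v\in H^0(\ell,E^*)$ gives a complete curve in $U$, by extending $v^2$ by zero on the image of $H_\ell$. These curves dominate the four-dimensional total space of $E^*$. By $(\dagger)$, the point they give over a general $(b,v)$ is independent of $\ell\ni b$. The squares $v^2$ span $\mathfrak{sp}(E_b)^*$, so $H_\ell(b)$ is independent of $\ell$. We obtain a rational connection on $E$ which is trivial along general lines.

Take $b$ general and extend a vector of $E_b$ as a constant along the general lines through $b$. This rational section can have poles only on finitely many lines through $b$. Near $b$ it is given by radial parallel transport, so it is holomorphic there, and hence everywhere. Thus $E$ is trivial and we have type III.

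\emph{Other surfaces.} The only other possibility is $M=\PP^1\times\PP^1$. Let $g$ be a projection. Over a small open set $B^\circ$ of its base, $U$ is the product of $T^*B^\circ$ with $U(\PP^1,\OO(c)\oplus\OO(-c))$, and $c\ge1$ by $(\dagger)$. Present the second factor as above, with characters $(1,1,c)$. The coordinates of negative character are $w_1,w_2,w_3$, with characters $-1,-1,-c$ and weights $2,2,1$.

Let $H$ be the closure of $\{w_3=0\}$. For $j,j'>0$, the lowest weight sections of $jH+j'g^*\OO(1)$ lie in $\OO(B^\circ)w_3^j$. These classes fill an open cone. By Lemma \ref{src}, some model has a source of dimension at most 1. As $\rho(Y_0)=2$, it has a boundary divisor, a contradiction.

\emph{Threefolds.} Here $U=T^*M$. By $(\dagger)$, $M$ has no covering family of rational curves of anticanonical degree 2, since the sections of their trivial conormal bundles would cover a divisor. Nor is $M$ a quadric, since the lines lift to cover the divisor of isotropic covectors. As $M$ has no divisorial contraction, Mori's classification of extremal rays \cite{Mo} and the classification of Fano threefolds \cite{IP} leave $\PP^3$ and the $\PP^2$-bundles $\PP(\mathcal V)$ over $\PP^1$ other than the product.

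In the last case $T^*\PP(\mathcal V)$ and $T^*\PP(\mathcal V^*)$ are related by a fibrewise MET, so they are equivariantly isomorphic in codimension one. The splitting type of $\mathcal V$ has a simple largest or smallest entry. So one of $\PP(\mathcal V)$ and $\PP(\mathcal V^*)$ has an extremal divisorial contraction. By Lemma \ref{src} this contradicts minimality. Hence we have type II.
\end{proof}

By Lemma \ref{del}, $X_0$ is the complement of the boundary divisors $D_1,\dots,D_s$ in a model of $Y$. For $J\subset\{1,\dots,s\}$ let $Y_J$ be the deletion with
\[
\OO(Y_J)=\{f\in\OO(U):\ord_{D_j}f\ge0\text{ for }j\in J\}.
\]
We compute the data $a,F,K,N$ of $D_j$ on a model of $Y_{\{j\}}$ containing $U$ in which $D_j$ is adjacent. Lemma \ref{one} then applies to $D_j$ alone when $a=1$.

In types II--IV, the MET $X_0'$ of $X_0$ has the same type and gives data $a',F',K'$. If $a=a'$, then by Lemma \ref{pole}(1) the images of $K$ and $K'$ in $Y_0$ have the same closure.

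\medskip
\noindent\textbf{2. Type II.} Here $a=a'=2$ for each $D_j$. By Lemma \ref{curve}(1), $K$ and $K'$ are conormal to a subvariety of $\PP^3$ and to its dual variety, both of dimension at most 1. So $K$ is conormal to a line $\ell_j$. By Lemma \ref{pole}(3), $D_j$ is the divisor of $T^*(\mathrm{Bl}_{\ell_j}\PP^3)$ lying over the exceptional divisor. In particular the lines are distinct, and $Y_J$ is isomorphic in codimension one to $T^*M_J$, where $M_J$ is a successive blow-up of the lines $\ell_j$, $j\in J$.

Any two of the lines meet. Otherwise their transversals have trivial normal bundle in the blow-up, against $(\dagger)$. So any three are coplanar or concurrent. Passing to $X_0'$ if necessary, we may assume they are coplanar. After they are blown up, their plane has normal bundle $\OO(-2)$, and it contracts to a singular point of a $\Q$-factorial projective variety. This contradicts Lemma \ref{src}, since sources are smooth.

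So there are at most two lines, and a maximal torus of $PGL_4$ preserves them. Thus $Y$ has full rank. This applies to every cone whose weights are all even, since $-1$ acts nontrivially in the other types.

\medskip
\noindent\textbf{3. Type I.} This covers every cone having a model whose source is a point. Here $U=V=\C^6$, and the $D_j$ correspond to distinct isotropic subspaces $A_j$ of dimension 2 or 3. We must find a maximal torus of $Sp(V)$ preserving all of them. For two subspaces one always exists. So Lemma \ref{hyp} applies to each $Y_{\{i,j\}}$, and the signs $\epsilon_{ij}$ are defined.

\begin{lemma}\label{ind}
If $\epsilon_{ij}=-1$ for all $i\ne j$ in $J$, then the $A_j$, $j\in J$, are linearly independent.
\end{lemma}

\begin{proof}
Take a model of $Y_J$ on which $L=\sum_{j\in J}D_j$ is semiample. The complement of $L$ is $V$. Let $F_j^+$ be the stratum dense in $D_j$, and let $q\in F_j$. Some homogeneous polynomial $f$, viewed as a section of a multiple $lL$, is nonzero at $q$. It has a pole of order $l$ along $D_j$, so $\deg f\ge l$. It also has least weight among the sections that are nonzero on $F_j^+$. Comparing with the $l$-th power of a general linear form gives $\deg f=l$. So some linear form, viewed as a section of $L$, is nonzero at $q$.

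For $i\ne j$, write this form as the sum of one vanishing on $A_j$ and one vanishing on $A_i$. As sections of $L$ they vanish on $D_j$ and $D_i$ respectively. Hence $q\notin D_i$. It follows that $F_j^-\setminus F_j\subset V$, so all the $D_j$ are adjacent in this model. By Lemma \ref{one}, $V^*\to\bigoplus A_j^*$ is surjective.
\end{proof}

Consider three subspaces. Suppose $\epsilon_{12}=1$, so that $\Lambda=A_1+A_2$ is Lagrangian. In a maximal torus preserving $\Lambda$ and $A_3$, take the cocharacter with weight $-1$ on $\Lambda$. It preserves all three subspaces, and the shifted weights on $V$ are 0 and 2. A function of shifted weight 0 is a polynomial on $\Lambda$. If it is regular along $D_1$ and $D_2$, then by Lemma \ref{pole}(3) it is invariant under translation by $A_1$ and $A_2$, hence constant. So the shift of $Y_{\{1,2,3\}}$ is a cone, and it has full rank by Step 2.

Suppose instead that all three signs are $-1$. By Lemma \ref{ind}, $V$ is the direct sum of the three subspaces, which are therefore planes. The pairing between any two has rank one, so it singles out a linear form on each, up to a scalar. As $\omega$ is nondegenerate, the two forms on $A_i$ are independent. The dual bases make up a symplectic basis of $V$, up to scalars.

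So any three subspaces are coordinate subspaces for one symplectic basis, and \eqref{sign} holds for them. It remains to exclude four subspaces. At most one is Lagrangian. If one is, the product of \eqref{sign} over the four triples gives $1=-1$. If none is, \eqref{sign} gives $\epsilon_{ij}=-\eta_i\eta_j$ for some signs $\eta_i$. Planes with equal $\eta$ are independent by Lemma \ref{ind}, and planes with opposite $\eta$ are orthogonal. This gives two orthogonal subspaces of $\C^6$ of total dimension 8, which is impossible. So $s\le3$, and $Y$ has full rank.

\medskip
\noindent\textbf{4. Types III and IV with one divisor.} We show that each $Y_{\{j\}}$ has full rank.

\emph{Type III.} If $a=2$, the linear functions on $Q$ are regular along $D_j$, so $a'=2$. By Lemma \ref{curve}(1), $K$ is conormal to a point of $\PP^2$. Then $K'$ is conormal to a line, against the same lemma. So $a=1$, and we have a morphism $F\to\PP(Q)$. Write points of $T^*\PP^2$ as pairs $(z,w)$ with $w\cdot z=0$. Up to normalization, $\alpha=w\cdot dz+v\wedge dv$ with $v\in Q$.

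Suppose $\dim F>0$ and $F\to\PP(Q)$ is constant, with value $A$. Then $F$ embeds in $T^*\PP^2$ as a complete variety, so it lies in the zero section. Hence a torus of $SL(Q)$ preserving $A$ preserves $K$. Shift so that $A$ has weight 0. All weights become even and nonnegative. The functions of weight 0 on $U$ are the polynomials in the coordinate on $A$, and this coordinate has a pole along $D_j$. So we have a cone, and Step 2 applies.

Suppose $F\to\PP(Q)$ is not constant. If $\dim F=2$, its fibres lie in the zero section, so $\alpha|_K=v\wedge dv\neq0$, which is false. So $F\simeq\PP^1$. By Lemma \ref{one}, $h^0(F,N)\le2$, so $F=\PP(Q)$. Thus $K$ is the graph of $v\mapsto(z(v),w(v))$, with homogeneous polynomials whose degrees add up to 2. Since
\[
w\cdot dz=-z\cdot dw=-v\wedge dv,
\]
both are linear, and the form $w(v)\cdot z(v')$ is nondegenerate. So there is a splitting $\C^3=\Pi\oplus\C o$ with $z\in\Pi$ and $w\cdot o=0$ along $K$.

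Such a splitting also exists in the remaining case, where $F$ is a point. In both cases the cocharacter of $PGL_3$ scaling $o$ fixes $K$ pointwise. Shifting by it or by its inverse, we make all weights at $[o]\in M$ equal to 1. Step 3 applies.

\emph{Type IV.} Here $M=\PP(V_0)$ and $E=\OO(1)^2\oplus\OO(-1)^2$, and the functions of weight one are the entries of $z_0\otimes w_1$. Passing to $X_0'$ exchanges $z_0$ with $w_1$, and $z_1$ with $w_0$. By Lemma \ref{curve}(1), $a=a'=1$. So if $w_1$ is not identically zero on $K$, then $K$ and $K'$ have a common dense open set. Call $D_j$ \emph{horizontal} if $\tau(K)=M$, and \emph{vertical} otherwise.

Let $D_j$ be vertical. Then $N$ is ample and globally generated. By Lemma \ref{one}, $w_1$ defines a finite morphism $F\to\PP(V_1^*)$. If $F$ were a curve, $F'$ would be a curve dominating the source of $X_0'$, against Lemma \ref{curve}(2). So $K$ is a single orbit, on which $w_1\ne0$.

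Let $D_j$ be horizontal, so that $\dim F=2$. The equation $\alpha|_K=0$ determines the weight two coordinate on $K$ from the others. So the finite map $F\to\PP(E^*)$ is birational onto its image. Let $F\to\tilde M\to M$ be the Stein factorization, with second map of degree $d$. Then $\tilde M\simeq\PP^1$, since $b_1(F)=0$. By Lemma \ref{curve}(2), the relatively ample bundle $N$ has degree 1 on the fibres of $F\to\tilde M$. Hence $F=\PP(A)$ for a Lagrangian subbundle $A$ of the pullback of $E^*$ to $\tilde M$.

The summand $\OO(1)^2$ of $E$ gives a map $\varphi:\OO(d)^2\to A^*$. By Lemma \ref{one}, $H^1(A^*)=0$, and all sections of $A^*$ come through $\varphi$ from the four-dimensional space $H^0(M,E)$.
\begin{itemize}
\item If $\varphi=0$, then $A^*=\OO(-d)^2$. So $d=1$ and $A=\{w_1=0\}$.
\item If $\varphi$ has rank 2, then $2d+2\le h^0(A^*)\le4$. So $d=1$ and $\varphi$ is an isomorphism. Being Lagrangian, $A$ is the graph $z_1=\partial\Psi/\partial w_1$ of a form $\Psi(z_0,w_1)$ of bidegree $(2,2)$.
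\item If $\varphi$ has rank 1, then $w_1$ defines a map $\tilde M\to\PP(V_1^*)$, of degree $e$ say. The image $\Gamma$ of $K$ in $\PP(V_0)\times\PP(V_1^*)$ is a curve, whose degrees over the two factors are in the ratio $d:e$. The bundle $A$ contains the line subbundle of those $z_1$ annihilated by $w_1$, which is $\OO(d-e)$. The kernel of $A^*\to\OO(e-d)$ contains the image of $\varphi$ and has positive degree. So $H^0(A^*)\to H^0(\OO(e-d))$ is both zero and surjective, and $e<d$. But $K'$ also has dimension 3, so it is horizontal, with the same $\Gamma$. This gives $d<e$, a contradiction.
\end{itemize}

If $\varphi=0$, the equation $\alpha|_K=0$ shows that $K$ is open in the zero section. In the other two possible cases, use the Hamiltonian flows of the forms $\Psi$. They translate $(z_1,w_0)$ by multiples of $(\partial\Psi/\partial w_1,-\partial\Psi/\partial z_0)$, and one of them moves $K$ into $\{z_1=0,\ w_0=0\}$. For a graph this is clear for $z_1$, and then $\alpha|_K=0$ gives $w_0=0$. For a single orbit, the only constraint on the derivatives of $\Psi$ at a point is Euler's relation, which matches $w_0\cdot z_0+w_1\cdot z_1=0$. In all cases $K$ is now preserved by a maximal torus of $(GL(V_0)\times GL(V_1))/\C^*$. So $Y_{\{j\}}$ has full rank.

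\medskip
\noindent\textbf{5. Types III and IV in general.} The cone $Y_0$ has full rank, so assume $s\ge1$. By Step 4 and Lemma \ref{full}, each $Y_{\{j\}}$ is (H3). We may change the weights of its coordinates $z_1,\dots,z_5$ by $(i,i,i',i',i+i')$ for any integers $i,i'$. After renumbering, they are $(0,\delta,0,\delta',c)$ with $\delta\ge\delta'\ge0$. The functions $z_1w_2$, $z_1z_3w_5$ and $w_2w_4z_5$ have positive weight, so
\[
\delta\le1,\qquad \delta+\delta'-3\le c\le1 .
\]

Suppose $\delta=1$. If $\delta'=1$, choose $i,i'\in\{0,1\}$ with $c+i+i'=1$. If $\delta'=0$, choose $i'=1$ and $i\in\{0,1\}$ with $c+i+1\in\{0,2\}$. Three of the weights are now 1. The other two are 0 or 2, and belong to independent characters. The point where only the two coordinates of weight 0 are nonzero is a fixed point of some $X_\theta$, with all weights 1. By Lemma \ref{del}, $Y$ has a model whose source is a point, and Step 3 applies.

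So we may assume $\delta=\delta'=0$ for every $j$. Then $SL_2\times SL_2$ acts on $Y_{\{j\}}$ with finite kernel and commutes with $\C^*$. It therefore preserves $U$ and $K$, and its Lie algebra embeds in $\OO(U)_2$. In type III, $\OO(U)_2=\mathfrak{sl}_3\oplus\mathfrak{sl}(Q)$, so one factor is $\mathfrak{sl}(Q)$. This is impossible, since $K$ is isotropic and $v\ne0$ on $K$. In type IV, $\mathfrak{sl}_2\oplus\mathfrak{sl}_2$ is a Levi subalgebra of $\OO(U)_2$, and it acts transitively on $M$. So we are in type IV, and every $D_j$ is horizontal, given by a Lagrangian subbundle $A_j\subset E^*$.

Suppose $s\ge2$. Over a small open set $M^\circ\subset M$, trivialize $E$ so that $A_1$ and $A_2$ are constant coordinate subspaces $A(h_1),A(h_2)\subset\C^4$. Then $\tau^{-1}(M^\circ)=T^*M^\circ\times\C^4$, and the vanishing of $\alpha$ gives $K_j=M^\circ\times(A_j\setminus0)$ there. By Lemma \ref{pole}(3), $\ord_{D_j}$ is induced by $\nu_{h_j}$, so $h_1\ne h_2$.

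Apply Lemma \ref{del} to $Y_{\{1,2\}}$ and the closure of $\tau^{-1}(M\setminus M^\circ)$. We find that $T^*M^\circ\times\Spec R$ has a small projective resolution, where $R$ is the ring of Lemma \ref{hyp} for $h_1,h_2$. A general fibre over $T^*M^\circ$ is such a resolution of $\Spec R$. But two distinct vectors in $\{\pm1\}^2$ are proportional or have determinant $\pm2$. This contradicts Lemma \ref{hyp}. Hence $s=1$, and $Y=Y_{\{1\}}$ has full rank. Theorem \ref{cones} is proved.\qed

\medskip
\noindent\textbf{6. Proof of Theorem \ref{contr}.} Identify $(Y,y)$ with the germ $(C,0)$ of Proposition \ref{wt}. Let $L$ be $\pi$-ample, and let $\widehat P$ be the completion of $\pi_*L$ at $y$. It is a reflexive module of rank one over $\widehat\OO=\widehat\OO_{C,0}$.

The ring $\widehat\OO$ is Cohen--Macaulay, and its singular locus has codimension at least 3 because $\pi$ is small. So $H^1(\OO)$ vanishes on the regular locus of $\Spec\widehat\OO$. The Euler derivation therefore lifts to the line bundle defined there by $\widehat P$, and hence to $\widehat P$. The lift acts on each finite-dimensional quotient $\widehat P/\mathfrak m^l\widehat P$. Its generalized eigenvectors thus span a finitely generated graded $\OO(C)$-module $P$ with completion $\widehat P$.

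The variety $\Proj\bigoplus_jP^{[j]}$, formed from the reflexive powers, is small and projective over $C$, and it agrees with $X$ after completion. So it is smooth along the central fibre, and hence everywhere by the $\C^*$-action. Thus $C$ is a cone, and Theorem \ref{cones} applies. Finally, $P$ and $\pi_*L$ have isomorphic completions, so their analytic germs are isomorphic. The two resolutions are therefore isomorphic over an analytic neighbourhood of $y$.\qed

\medskip
\noindent\textbf{7. Proof of Theorem \ref{main}.} A birational map $X\dashrightarrow X'$ of hyperk\"ahler manifolds is an isomorphism in codimension one. Following \cite{BHL}, let $H$ be the proper transform of an ample divisor on $X'$, and run a minimal model program for $(X,\epsilon H)$. With scaling it terminates \cite{BCHM}. Since $H$ is movable, every contraction $X_i\to Y_i$ is small.

If $X_i$ is smooth, Theorem \ref{contr} identifies it locally over $Y_i$ with some $X_\theta$, where $\theta$ is the class of $-H$. The flop is then locally $X_{-\theta}$, so $X_{i+1}$ is again a hyperk\"ahler manifold. Let $\Sigma_i$ be the set of points of type (H3) or (H4). It is finite, because these cones have only singularities of type (H1) away from the vertex. Statements (1) and (2) now follow from the description of the models in \S1. At the end $H$ is semiample and defines a small morphism to the smooth variety $X'$, which must be an isomorphism.\qed

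\section{Higher dimensions}

The classification also describes the flops of hyperk\"ahler manifolds of any dimension, up to and including codimension 3.

\begin{theorem}
Every birational map between hyperk\"ahler manifolds of dimension $2n\ge6$ is a composite of flops $X_i\to Y_i\leftarrow X_{i+1}$ of hyperk\"ahler manifolds with the following property. There is a closed set $Z_i\subset Y_i$ of codimension at least $8$, with preimages of codimension at least $4$, such that near any singular point of $Y_i\setminus Z_i$ the flop is analytically the product of $\C^{2n-6}$ with a flop $X_\theta\dashrightarrow X_{-\theta}$ of type {\rm(H1)--(H4)}.
\end{theorem}

\begin{proof}
Factor the map as in Step 7. The $X_i$ are smooth by \cite{Na1}. By \cite{Ka}, the iterated singular loci stratify $Y_i$ by symplectic leaves, and both contractions are semismall. Let $Z_i$ be the union of the strata of codimension at least 8.

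For $y\notin Z_i$ let $C$ be given by Proposition \ref{wt}. Its Poisson bracket has rank at least $2n-6$ at the vertex. If the bracket is nonzero there, we find $f,g$ of weight 1 with $\{f,g\}=1$. Their Hamiltonian fields commute and lower weights, so they are locally nilpotent and split off a graded factor $\C^2$. Repeating this gives $C=\C^{2n-6}\times C'$ with $\dim C'=6$.

The argument of Step 6 identifies $X_i$ near $y$ with a smooth model of $C$. Since $\Cl(C)=\Cl(C')$, this is the product of $\C^{2n-6}$ with a smooth model of $C'$. So $C'$ is a cone, and Theorem \ref{cones} applies.
\end{proof}

Some set $Z_i$ must be removed in general, since the stratified Mukai flops of Markman \cite{Ma}, such as that of $T^*\mathrm{Gr}(2,5)$, are not hypertoric. We do not know whether all flops of hyperk\"ahler eightfolds are locally hypertoric.

\begin{thebibliography}{BCHM}
\bibitem[ASV]{ASV} E. Amerik, A. Soldatenkov, M. Verbitsky, \emph{Birational geometry of hyperkahler manifolds and the Hu--Yau conjecture}, arXiv:2510.24454.
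\bibitem[AS]{AS} E. Arbarello, G. Sacc\`a, \emph{Singularities of moduli spaces of sheaves on K3 surfaces and Nakajima quiver varieties}, Adv. Math. 329 (2018).
\bibitem[BCS]{BCS} G. Bellamy, A. Craw, T. Schedler, \emph{Birational geometry of quiver varieties and other GIT quotients}, arXiv:2212.09623.
\bibitem[BB]{BB} A. Bia\l ynicki-Birula, \emph{Some theorems on actions of algebraic groups}, Ann. of Math. 98 (1973).
\bibitem[BCHM]{BCHM} C. Birkar, P. Cascini, C. Hacon, J. McKernan, \emph{Existence of minimal models for varieties of log general type}, J. Amer. Math. Soc. 23 (2010).
\bibitem[BF]{BF} M. Brion, B. Fu, \emph{Symplectic resolutions for conical symplectic varieties}, Int. Math. Res. Not. (2015).
\bibitem[BHL]{BHL} D. Burns, Y. Hu, T. Luo, \emph{HyperK\"ahler manifolds and birational transformations in dimension 4}, arXiv:math/0004154.
\bibitem[CN]{CN} J. Cheeger, A. Naber, \emph{Regularity of Einstein manifolds and the codimension 4 conjecture}, Ann. of Math. 182 (2015).
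\bibitem[CMSB]{CMSB} K. Cho, Y. Miyaoka, N. Shepherd-Barron, \emph{Characterizations of projective space and applications to complex symplectic manifolds}, Adv. Stud. Pure Math. 35 (2002).
\bibitem[DS]{DS} S. Donaldson, S. Sun, \emph{Gromov--Hausdorff limits of K\"ahler manifolds and algebraic geometry}, I: Acta Math. 213 (2014); II: J. Differential Geom. 107 (2017).
\bibitem[Ein]{Ein} L. Ein, \emph{Varieties with small dual varieties I}, Invent. Math. 86 (1986).
\bibitem[HS]{HS} T. Hausel, B. Sturmfels, \emph{Toric hyperk\"ahler varieties}, Doc. Math. 7 (2002).
\bibitem[HY]{HY} Y. Hu, S.-T. Yau, \emph{HyperK\"ahler manifolds and birational transformations}, arXiv:math/0111089.
\bibitem[IP]{IP} V. Iskovskikh, Yu. Prokhorov, \emph{Fano varieties}, Encyclopaedia Math. Sci. 47, Springer, 1999.
\bibitem[Ka]{Ka} D. Kaledin, \emph{Symplectic singularities from the Poisson point of view}, J. Reine Angew. Math. 600 (2006).
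\bibitem[Kn]{Kn} H. Konno, \emph{Variation of toric hyperK\"ahler manifolds}, Internat. J. Math. 14 (2003).
\bibitem[LL]{LL} D. Li, Y. Li, \emph{Isolated symplectic singularities admitting symplectic resolutions}, arXiv:2611.04630.
\bibitem[Ma]{Ma} E. Markman, \emph{Brill--Noether duality for moduli spaces of sheaves on K3 surfaces}, J. Algebraic Geom. 10 (2001).
\bibitem[Mo]{Mo} S. Mori, \emph{Threefolds whose canonical bundles are not numerically effective}, Ann. of Math. 116 (1982).
\bibitem[Mu]{Mu} S. Mukai, \emph{Symplectic structure of the moduli space of sheaves on an abelian or K3 surface}, Invent. Math. 77 (1984).
\bibitem[Ng]{Ng} T. Nagaoka, \emph{The universal Poisson deformation of hypertoric varieties and some classification results}, arXiv:1810.02961.
\bibitem[Na1]{Na1} Y. Namikawa, \emph{On deformations of $\Q$-factorial symplectic varieties}, J. Reine Angew. Math. 599 (2006).
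\bibitem[Na2]{Na2} Y. Namikawa, \emph{Flops and Poisson deformations of symplectic varieties}, Publ. RIMS 44 (2008); corrections and addendum, arXiv:2601.01131.
\bibitem[Na3]{Na3} Y. Namikawa, \emph{Towards a characterization of toric hyperk\"ahler varieties among symplectic singularities}, I, and II (arXiv:2603.27454).
\bibitem[NO]{NO} Y. Namikawa, Y. Odaka, \emph{Canonical torus action on symplectic singularities}, arXiv:2503.15791.
\bibitem[Ro]{Ro} D. Roytenberg, \emph{On the structure of graded symplectic supermanifolds and Courant algebroids}, Contemp. Math. 315 (2002).
\bibitem[Te]{Te} C. Teleman, \emph{The quantization conjecture revisited}, Ann. of Math. 152 (2000).
\bibitem[WW]{WW} J. Wierzba, J. Wi\'sniewski, \emph{Small contractions of symplectic 4-folds}, Duke Math. J. 120 (2003); arXiv:math/0201028.
\bibitem[Zh]{Zh} Q. Zhang, \emph{Rational connectedness of log $\Q$-Fano varieties}, J. Reine Angew. Math. 590 (2006).
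\end{thebibliography}

\end{document}
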